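\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\title{Deterministic Dictionaries Cannot Run in Constant Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{reduction}[theorem]{Reduction}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\polylog}{\mathrm{polylog}\,}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\eps}{\varepsilon}
\newcommand{\calP}{\mathcal{P}}

\begin{document}

\maketitle

\begin{abstract}
Hashing maintains a dictionary of $n$ keys in linear space and constant time
per operation. Whether randomness is needed for this has been open since the
1980s. We prove that it is. In the cell-probe model, for keys and words of
$C\lg n$ bits (any constant $C>1$) and space $n\cdot\polylog n$, a
deterministic dictionary obeys the following bounds:
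\begin{itemize}
\item if updates take polylogarithmic time, queries need
  $\lg\lg\lg n-O(1)$ probes.
\item if queries take constant time, updates need time $n^{\Omega(1)}$.
\end{itemize}
For slightly longer keys, the same bounds hold for any polynomial space. They
hold even if updates are amortized, there are no deletions, and a query only
asks for one bit attached to a key that is known to be present. Earlier
superconstant bounds for this problem were confined to restricted classes of
algorithms.
\end{abstract}


\section{Introduction}

In the cell-probe model \cite{yao81}, a data structure lives in $S$ cells of
$w$ bits, and an operation pays only for the cells that it reads or writes.
Nothing is remembered between operations except the cells. A lower bound in
this model applies to a word RAM with any instruction set.

The model was introduced to study the \emph{dictionary} problem: store up to
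$n$ keys from a universe $[u]$, so that one can tell whether a given key is
present. For a static set, linear space and constant query time are achievable
\cite{fks84}. For a dynamic set, Dietzfelbinger et al.~\cite{dkm94} obtain the
same bounds with constant expected amortized update time. Their queries are
deterministic, but their updates choose random hash functions.

Can the updates be deterministic too? Proving that they cannot is one of the
five open problems of P\v{a}tra\c{s}cu recorded by Thorup~\cite{thorup13}.
Previous work falls into three groups.

\paragraph{Deterministic upper bounds.}
In linear space, constant query time is possible with update time $O(n^\eps)$,
for any fixed $\eps>0$ \cite{miltersen98,hmp01}. Pagh~\cite{pagh00} achieves
query time $(\lg\lg n)^{O(1)}$ with polylogarithmic updates. Exponential search
trees \cite{at07} support all operations in time $O(\sqrt{\lg n/\lg\lg n})$.

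\paragraph{Lower bounds in restricted models.}
For a class of deterministic schemes built from trees of hash functions,
Dietzfelbinger et al.~\cite{dkm94} show that query time $k$ forces amortized
insertion time $\Omega(k\,n^{1/k})$. Mehlhorn, N\"aher and Rauch~\cite{mnr90}
analyze a related game. Sundar~\cite{sundar91} proves an amortized bound of
$\Omega(\lg\lg n/\lg\lg\lg n)$ in a multilevel hashing model. These results are
the closest to ours, and each of them prescribes how the data structure is
organized. Tight cell-probe bounds are known when the queries are required to
be nonadaptive \cite{lpppyz24}.

\paragraph{Dynamic cell-probe lower bounds.}
The epoch method of Fredman and Saks~\cite{fs89} has led to superlogarithmic
bounds for other problems \cite{larsen12,ly23,ko26}. These proofs fix a
distribution on the operations in advance. Against any such distribution,
hashing runs in constant expected time, so a lower bound for dictionaries must
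choose its keys by inspecting the algorithm. To our knowledge, no superconstant
bound was known for unrestricted deterministic dictionaries with $O(n)$ cells.

\subsection{New Results}

Let $t$ be the worst-case number of probes of a query, and let $t_u$ be the
amortized update time. Throughout, $S\ge n$, the number $t_u$ is a positive
integer, and keys and addresses fit in a word: $u,S\le 2^w$. We write $\lg$ for
the binary logarithm.

\begin{theorem}\label{thm:main}
Fix $0<\eps<1$, and let $w\le 2^{(\lg n)^{1-\eps}}$. Assume one of the
following:
\begin{enumerate}
\item[(a)] $u\ge n^{1+\eps}$ and $S\le n\cdot 2^{(\lg n)^{1-\eps}}$;
\item[(b)] $\lg u\ge \lg n\cdot\lg\lg n$ and $S\le n^{1/\eps}$.
\end{enumerate}
Then any deterministic dictionary with $t_u\le 2^{(\lg n)^{1-\eps}}$ has
$t\ge\lg\lg\lg n-O(1)$, and any deterministic dictionary with $t=O(1)$ has
$t_u=n^{\Omega(1)}$.
\end{theorem}

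The second conclusion matches the $n^\eps$ update time of
\cite{miltersen98,hmp01}, apart from the dependence of the exponent on $t$. We
do not know whether the first conclusion is tight.

Some relation between space and universe is necessary. When $u=n^{O(1)}$, a
trie of degree $n^{\delta}$ has constant depth and uses $O(n^{1+\delta})$
cells. Our general trade-off shows that such a polynomial overhead is
unavoidable for constant time when $u\ge n^{1+\eps}$ and $w=O(\lg n)$:

\begin{theorem}\label{thm:tradeoff}
Let $\beta=\max\{2^{10},\,w,\,2t_u+3^t\}$ and $c_t=64^{2^t}/16$. Any
deterministic dictionary satisfies
\[
  n<2\beta^{c_t}
  \qquad\textnormal{or}\qquad
  \frac uS<\Big(4\beta^{c_t}\cdot\frac Sn\Big)^{t+1}.
\]
\end{theorem}

The proof uses only insertions, and charges them only for the cells that they
change. It also covers one-bit retrieval, dynamic perfect hashing, adjacency
queries in sparse graphs, and randomized hash tables whose memory is visible to
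the adversary.

\subsection{Lopsided Games on the Tree of Versions}

Our proof shares two features with P\v{a}tra\c{s}cu's treatment of data structures through
lopsided set disjointness \cite{patrascu11}. There, a dynamic data structure is
unfolded into a tree of versions, and a cell probe becomes an exchange in which
the two sides pay very different prices. When $k$ queries advance together, the
querier names a \emph{set} of $k$ cells, at about $\lg(S/k)$ bits per query,
and the memory answers with $kw$ bits. (This accounting goes back to
\cite{pt06}, and the asymmetric game to \cite{mnsw98}.)

We cannot use the reductions of \cite{patrascu11} as a black box, because their
conclusions hold for randomized structures. Instead, we perform a similar exchange
one probe at a time while walking down the tree of versions. We keep only the
keys whose next probe falls in a chosen set of $k$ cells, which shrinks the
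universe by a factor of about $S/k$. We then publish the contents of these
cells, as in the cell-probe elimination of \cite{pt06}. When no probes remain,
a counting argument finishes the proof.

The obstacle is that the published cells keep changing. They may hold the seed
of a hash function, and the data structure may replace this seed after we have
chosen our colliding keys. We therefore prove a stronger statement, which
defeats a whole \emph{family} of query algorithms at once, one for each future
value of the published bits.

The main new step (Claim~\ref{clm:list}) says that a data structure cannot keep
many unrelated hash functions up to date. After a suitable batch of insertions,
there is a short list of address functions such that any algorithm in the
family that spreads its first probes, and still has a chance of being correct,
agrees with the list on many keys. The length of the list does not depend on
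the number of published bits. We can then create collisions for the entire
list.

Two other ingredients are borrowed. Phases of rapidly decreasing length come
from \cite{fs89}, and an adversary that inserts colliding keys appears in
\cite{dkm94}. Our random choice of cells is a form of cell sampling
\cite{ptw10,larsen12}.

\paragraph{Organization.}
In \S\ref{sec:reductions} we define a minimal problem and reduce it to the
others. In \S\ref{sec:versions} we state the lemma about families of query
algorithms and derive both theorems from it. The lemma is proved in
\S\ref{sec:proof}.


\section{One Bit Is Enough}\label{sec:reductions}

In the \emph{retrieval} problem, an update inserts a new key $x$ together with
a bit $b$. A query for an inserted key must return its bit. A query for any
other key may return anything.

A \emph{version} is a sequence $\pi$ of at most $n$ pairs
$(x,b)\in[u]\times\{0,1\}$ with distinct keys. Its length is $|\pi|$. The
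versions form a tree, rooted at the empty sequence, and the descendants of
$\pi$ (including $\pi$) are its \emph{extensions}. A \emph{scheme} consists of:
\begin{description}
\item[memories:] a state $M_\pi$ of the $S$ cells for every version $\pi$.
\item[queries:] for every key $x$, a decision tree that probes at most $t$
  cells, and returns $b$ on $M_\pi$ whenever $(x,b)$ occurs in $\pi$.
\end{description}
An insertion \emph{writes} the cells in which the memories before and after it
differ. Let $\cost(\pi,\pi')$ be the total number of writes on the path from
$\pi$ to its extension $\pi'$. The scheme has update time $t_u$ if every path
from the root costs at most $t_u n$.

A deterministic retrieval structure with amortized update time $t_u$ is a
scheme. We prove Theorems~\ref{thm:main} and~\ref{thm:tradeoff} for all
schemes. The next two reductions transfer them to dictionaries and to the other
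problems.

\begin{reduction}
A deterministic solution to any of the following problems gives a scheme:
\begin{enumerate}
\item the dictionary problem under insertions, with the same parameters;
\item adjacency queries in an $n$-vertex graph under $n$ edge insertions, with
  the same parameters and $u=\binom n2$;
\item perfect hashing, where each inserted key receives its own permanent slot
  in $[S]$ and a query returns this slot. Here the space doubles, and $t$ and
  $t_u$ grow by one.
\end{enumerate}
\end{reduction}

\begin{proof}
For a dictionary, insert $x$ if its bit is 1, and do nothing otherwise.
Adjacency is the dictionary problem on pairs of vertices. For perfect hashing,
keep the bits in an array indexed by the slots.
\end{proof}

\begin{reduction}
Consider a retrieval structure with a fixed initial memory and randomized
updates, whose queries are deterministic given the memory and are always
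correct. Suppose that $n$ insertions make at most $t_u n$ expected writes
against every adversary that sees the memory before choosing each insertion.
Then there is a scheme with the same parameters.
\end{reduction}

\begin{proof}
Consider a game of $n$ rounds. The adversary names an insertion. The other
player picks any memory on which the queries are correct for the new version,
and pays for the cells changed. This is a finite game of perfect information.
By backward induction it has a value $v$, and the adversary can force a payment
of at least $v$ in every play. Hence $v\le t_u n$. An optimal deterministic
strategy of the other player defines the memories $M_\pi$.
\end{proof}


\section{A Walk in the Tree of Versions}\label{sec:versions}

Fix a scheme for the rest of the paper.

\subsection{Calm Versions}

An amortized data structure can save up work and spend it during a short phase.
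We prevent this by making it spend its savings first; see
\cite{fms97,bf02} for earlier arguments of this kind. Call a version $\pi$
\emph{$\kappa$-calm} if every extension $\pi'$ satisfies
$\cost(\pi,\pi')\le\kappa\,(|\pi'|-|\pi|)$.

\begin{lemma}\label{lem:calm}
There is a $2t_u$-calm version of length at most $n/2$. Furthermore, if $\pi$
is $\kappa$-calm and $\pi'$ extends it by $\ell$ insertions, then at most
$\kappa\ell$ more insertions lead from $\pi'$ to a $(\kappa+1)$-calm version.
\end{lemma}

\begin{proof}
Choose $\pi$ to maximize $\cost(\emptyset,\pi)-2t_u|\pi|$. By maximality, it is
$2t_u$-calm. The maximum is nonnegative, so $2t_u|\pi|\le t_u n$.

For the second statement, choose an extension $\pi''$ of $\pi'$ to maximize
$\cost(\pi',\pi'')-(\kappa+1)e$, where $e=|\pi''|-|\pi'|$. It is
$(\kappa+1)$-calm, and
$(\kappa+1)e\le\cost(\pi',\pi'')\le\cost(\pi,\pi'')\le\kappa(\ell+e)$.
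Thus $e\le\kappa\ell$.
\end{proof}

\subsection{Defeating Many Queriers at Once}

A \emph{$j$-probe program} $P$ has a \emph{domain} $T_P\subseteq[u]$, and a
decision tree for each $x\in T_P$ that makes exactly $j$ probes and returns a
bit. (Shallower trees can be padded.) These trees are arbitrary, and need not
be related to the queries of the scheme. We say that $P$ \emph{fails on $x$ in
version $\pi$} if $x\in T_P$, some pair $(x,b)$ occurs in $\pi$, and the tree
for $x$ returns $1-b$ on $M_\pi$.

Define $c_0=4$ and $c_j=16c_{j-1}^2$, so that $c_j=64^{2^j}/16$.

\begin{lemma}[elimination]\label{lem:elim}
Let $j,\kappa\ge0$, $s\ge1$ and $\beta\ge\max\{2^{10},w,\kappa+3^j\}$ be
integers. Suppose we are given:
\begin{itemize}
\item a $\kappa$-calm version $\pi$ with $|\pi|+\beta^{c_j}s\le n$;
\item a set $X\subseteq[u]$ with $|X|\ge S\cdot(S/s)^{j+1}$;
\item a family $\calP$ of at most $2^s$ programs with $j$ probes, each having
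  $T_P\subseteq X$ and $|T_P|\ge|X|/\beta$.
\end{itemize}
Then at most $\beta^{c_j}s$ insertions lead from $\pi$ to a
$(\kappa+3^j)$-calm version in which every program of $\calP$ fails on one of
the newly inserted keys.
\end{lemma}

One should think of $s$ as the number of published bits. A large $s$ costs
insertions, but it reduces the factor $S/s$ lost in the universe at each probe.
We exploit this by starting with a large $s$, although the initial family has
only one member.

\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}]
Suppose both inequalities are false, and let
$s=\lfloor n/(2\beta^{c_t})\rfloor$. Then $s\ge1$, so
$s\ge n/(4\beta^{c_t})$, and therefore $u\ge S(S/s)^{t+1}$. Apply
Lemma~\ref{lem:elim} with $j=t$, $\kappa=2t_u$, $X=[u]$, and the calm version
from Lemma~\ref{lem:calm}. Let the family consist of the query algorithm of the
scheme, with domain $[u]$. We obtain a version in which a query returns the
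wrong bit, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $n$ is large and $t\le\lg\lg\lg n$. Under either (a) or (b),
we have $\lg\frac uS-(t+1)\lg\frac Sn\ge\frac\eps2\lg n$. Hence each
alternative of Theorem~\ref{thm:tradeoff} implies
\begin{equation}\label{eq:final}
  (t+1)(2+c_t\lg\beta)~\ge~\tfrac\eps2\lg n .
\end{equation}
If $t=O(1)$, this gives $\beta=n^{\Omega(1)}$. Since $w=n^{o(1)}$, it follows
that $t_u=n^{\Omega(1)}$.

Now let $t_u\le2^{(\lg n)^{1-\eps}}$, so $\lg\beta=O((\lg n)^{1-\eps})$. If
$t\le\lg\lg\lg n-\lg(12/\eps)$, then
$c_t\le2^{6\cdot2^t}\le(\lg n)^{\eps/2}$. The left side of \eqref{eq:final}
would then be $o(\lg n)$, which is impossible.
\end{proof}


\section{Proof of the Elimination Lemma}\label{sec:proof}

The proof is by induction on $j$. We use two standard facts.

\begin{fact}[Chernoff bound]\label{fact:chernoff}
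A sum of independent random variables in $[0,z]$, with mean at least $\mu$, is
below $\mu/2$ with probability at most $e^{-\mu/(8z)}$.
\end{fact}

\begin{fact}[hitting sets]\label{fact:hit}
Let $k,\gamma$ be positive integers. Given at most $2^k$ sets, each containing
at least a $1/\gamma$ fraction of a nonempty finite ground set, some set of at
most $\gamma k$ elements meets them all.
\end{fact}

The second holds because $\gamma k$ random elements miss one of the sets with
probability at most $2^ke^{-k}<1$. We also record that the hypotheses of the
lemma imply
\begin{equation}\label{eq:large}
  S\ge n\ge\beta^{c_j}s
  \qquad\textnormal{and}\qquad
  |X|\ge S\cdot\frac Ss\ge\beta^4S\ge\beta^4n .
\end{equation}

\subsection{No Probes}

Let $j=0$, so that each program gives a fixed answer for each key of its
domain. By \eqref{eq:large}, each domain has at least $|X|/(2\beta)$ keys that
do not occur in $\pi$. Give every key of $X$ outside $\pi$ an independent
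uniform bit. By Fact~\ref{fact:chernoff}, a given program is wrong on at least
$|X|/(8\beta)$ of these keys, except with probability
$e^{-|X|/(32\beta)}<2^{-s}$. Fix the bits so that this holds for all programs.

By Fact~\ref{fact:hit}, some set of at most $8\beta s$ of these keys contains
a mistake of every program. Insert these keys with their bits, and continue to
a $(\kappa+1)$-calm version using Lemma~\ref{lem:calm}. The mistakes persist,
since the programs do not read the memory. The number of insertions is at most
$8\beta s(\kappa+1)\le\beta^4s$.

\subsection{Removing a Probe}

Let $j\ge1$, and write $c=c_{j-1}$. For $x\in T_P$, let $h_P(x)$ be the address
of the first probe that $P$ makes for $x$. This address does not depend on the
memory.

A \emph{patch} $\Delta$ is a set of cells together with a content for each. We
write $|\Delta|$ for the number of cells, and $M[\Delta]$ for the memory $M$
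overwritten by $\Delta$. Since $w\le\beta$, there are at most $2^{3\beta k}$
patches of at most $k$ cells. Likewise, there are at most $2^{2\beta k}$ sets
of at most $k$ cells, and the same bound holds for sets of keys.

Given a version $\sigma$ and a patch $\Delta$, define the $(j-1)$-probe program
$P^{\sigma,\Delta}$ as follows. It simulates $P$, but takes the result of the
first probe from $M_\sigma[\Delta]$, which is hardwired. It makes the other
probes to the actual memory, and substitutes the content from $\Delta$ whenever
the probed cell belongs to $\Delta$.

\begin{claim}\label{clm:sim}
Let $\sigma'$ extend $\sigma$, and let $\sigma''$ extend $\sigma'$. Let
$\Delta$ agree with $M_{\sigma''}$ and include all cells written between
$\sigma'$ and $\sigma''$. Suppose the cell $h_P(x)$ belongs to $\Delta$, or is
not written between $\sigma$ and $\sigma'$. If $P^{\sigma,\Delta}$ fails on $x$
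in $\sigma'$, then $P$ fails on $x$ in $\sigma''$.
\end{claim}

\begin{proof}
The cell $h_P(x)$ has the same content in $M_\sigma[\Delta]$ and in
$M_{\sigma''}$. Also, $M_{\sigma'}[\Delta]=M_{\sigma''}$. Thus the two
executions see the same contents and return the same answer. The key $x$ has
the same bit in $\sigma'$ and in $\sigma''$.
\end{proof}

We will run three phases, passing through versions $\pi=\pi_0,\pi_1,\pi_2,\pi_3$.
Phase $i$ applies the lemma for $j-1$ probes with parameters $\beta_i$ and
$s_i$, so it makes at most $\ell_i=\beta_i^{\,c}s_i$ insertions. Put
$m=\beta^{4c+6}$, and define the parameters starting from the last phase:
\[
\begin{array}{llll}
 & \beta_3=\beta^2m,\quad & s_3=\beta^4ms,\quad
   & \ell_3=\beta^{4c^2+12c+10}s;\\[2pt]
g=\beta\ell_3, & \beta_2=\beta^2, & s_2=\beta^2g,
   & \ell_2=\beta^{2c+2}g=\beta^{4c^2+14c+13}s;\\[2pt]
H=\beta^2mg,\quad & \beta_1=\beta^2, & s_1=\beta^2H,
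   & \ell_1=\beta^{2c+2}H=\beta^{4c^2+18c+21}s.
\end{array}
\]
Since $c\ge4$, we have
$\ell_1+\ell_2+\ell_3\le\beta^{4c^2+18c+22}s\le\beta^{16c^2}s=\beta^{c_j}s$.
Hence every phase has room for its insertions, and the total is as promised.

By induction, $\pi_i$ will be $(\kappa+i\cdot3^{j-1})$-calm. This is the
required guarantee for $\pi_3$, and it shows that each $\beta_i\ge\beta$ is
large enough for its phase. In particular, every $\pi_i$ is $\beta$-calm, and
phase $i$ writes at most $\beta\ell_i$ cells. Finally, $s_i\ge s$, so any set
of at least $S(S/s)^j$ keys may serve as the ground set of a phase. The first
two phases use $X$ itself.

In each phase it remains to specify a family, and to check its cardinality and
the sizes of its domains.

\subsection{Phase 1: Concentrated Probes}

Call a cell \emph{heavy} for $P$ if it equals $h_P(x)$ for more than $|X|/H$
keys $x\in T_P$. There are at most $H$ such cells. Call $P$
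\emph{concentrated} if at least $|X|/(2\beta)$ keys of $T_P$ have a heavy first
cell.

The family of Phase 1 contains $P^{\pi_0,\Delta}$ for every concentrated $P$
and every patch with $|\Delta|\le2H$. Its domain is restricted to the keys
whose first cell is heavy for $P$. There are at most
$2^{s+6\beta H}\le2^{s_1}$ programs, and their domains have at least
$|X|/\beta_1$ keys. The induction hypothesis gives $\pi_1$.

\begin{claim}\label{clm:heavy}
However Phases 2 and 3 are played, every concentrated program fails in $\pi_3$
on a key inserted in Phase 1.
\end{claim}

\begin{proof}
Let $\Delta$ consist of the heavy cells of $P$ and the cells written after
$\pi_1$, with their contents in $M_{\pi_3}$. Then
$|\Delta|\le H+\beta(\ell_2+\ell_3)\le2H$. So $P^{\pi_0,\Delta}$ fails in
$\pi_1$ on a key of Phase 1 whose first cell is in $\Delta$. Apply
Claim~\ref{clm:sim} to $\pi_0,\pi_1,\pi_3$.
\end{proof}

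Call the other programs of $\calP$ \emph{spread}, and remove from their domains
all keys with a heavy first cell. From now on, a spread program satisfies
\begin{equation}\label{eq:spread}
  |T_P|\ge\frac{|X|}{2\beta},
  \qquad\textnormal{and}\qquad
  |\{x\in T_P: h_P(x)=a\}|\le\frac{|X|}H \textnormal{ for every cell } a .
\end{equation}

\subsection{Phase 2: Learning the Hash Functions}

Consider a list $L=(P_1,\dots,P_k)$ of spread programs. The \emph{fresh keys}
of $P_i$ are those that it sends to a new address:
\[
  \Phi_i(L)=\big\{x\in T_{P_i} ~:~ h_{P_i}(x)\ne h_{P_r}(x)
  \textnormal{ for all } r<i \textnormal{ with } x\in T_{P_r}\big\}.
\]
The list is \emph{diverse} if $|\Phi_i(L)|\ge|X|/(4\beta)$ for all $i$. For a
set $C$ of cells, let $Z(L,C)$ be the set of keys $x$ such that
$x\in T_{P_i}$ and $h_{P_i}(x)\in C$ for some $i$.

The family of Phase 2 has one member for each choice of:
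\begin{itemize}
\item a diverse list $L=(P_1,\dots,P_m)$, and an index $i\le m$;
\item a set $C$ of cells, a set $F$ of keys, and a patch $\Delta$, each of size
  at most $g$.
\end{itemize}
This member is $P_i^{\pi_1,\Delta}$, restricted to the domain
$\Phi_i(L)\setminus(Z(L,C)\cup F)$.

Since $ms\le g$, the family has at most
$2^{ms}\cdot m\cdot2^{7\beta g}\le2^{9\beta g}\le2^{s_2}$ members. By
\eqref{eq:spread}, we have $|Z(L,C)|\le mg|X|/H=|X|/\beta^2$. By
\eqref{eq:large}, we have $|F|\le g\le n\le|X|/\beta^2$. Thus each domain has
at least $|X|\big(\frac1{4\beta}-\frac2{\beta^2}\big)\ge|X|/\beta_2$ keys. The
induction hypothesis gives $\pi_2$.

Let $Y$ be the set of keys inserted in Phase 2, and let $W$ be the set of cells
written in it. We have $|Y|\le\ell_2$ and $|W|\le\beta\ell_2$. Call a spread
program \emph{alive} if there is an extension of $\pi_2$ by at most $\ell_3$
insertions in which it fails on no key of $Y$. This property is determined
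before Phase 3 begins. A spread program that is not alive will fail in $\pi_3$
regardless of what we do next.

\begin{claim}\label{clm:list}
There is no diverse list of $m$ alive programs.
\end{claim}

\begin{proof}
Suppose $L=(P_1,\dots,P_m)$ is such a list. The proof has three steps:
\begin{enumerate}
\item We cover the keys of $Y$ that have many addresses in $W$ by one set
  $Z(L,C)$.
\item We show that each $P_i$ sends more than $g$ of its remaining fresh keys
  in $Y$ to $W$.
\item We count these incidences in two ways.
\end{enumerate}

For step 1, define for each $y\in Y$ the set
\[
  N(y)=W\cap\{h_{P_i}(y) : i\le m,\ y\in\Phi_i(L)\}.
\]
By the definition of fresh keys, different indices $i$ contribute different
cells. Call $y$ \emph{crowded} if $|N(y)|\ge\beta^{2c+4}$. Since
$|W|\le\beta\ell_2=\beta^{2c+4}\ell_3$, the set $N(y)$ of a crowded key
contains at least a $1/\ell_3$ fraction of $W$. There are at most
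$u\le2^\beta$ crowded keys. By Fact~\ref{fact:hit}, some set $C$ of at most
$\beta\ell_3=g$ cells meets all their sets $N(y)$. (Take $C=\emptyset$ if no
key is crowded.) Every crowded key then belongs to $Z(L,C)$.

For step 2, fix $i$ and let
\[
  F_i=\big\{y\in(Y\cap\Phi_i(L))\setminus Z(L,C) ~:~ h_{P_i}(y)\in W\big\}.
\]
Assume that $|F_i|\le g$. Let $\sigma$ be an extension of $\pi_2$ witnessing
that $P_i$ is alive. Let $\Delta$ consist of the cells written between $\pi_2$
and $\sigma$, with their contents in $M_\sigma$. Since $\pi_2$ is $\beta$-calm,
$|\Delta|\le\beta\ell_3=g$. Therefore $(L,i,C,F_i,\Delta)$ describes a member
of the family of Phase 2. Although we selected this member after the phase, the
family contained all such choices from the start.

This member fails in $\pi_2$ on some $y\in Y\cap\Phi_i(L)$ outside
$Z(L,C)\cup F_i$. By the definition of $F_i$, the cell $h_{P_i}(y)$ is not in
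$W$. Claim~\ref{clm:sim}, applied to $\pi_1,\pi_2,\sigma$, shows that $P_i$
fails on $y$ in $\sigma$. This contradicts the choice of $\sigma$, so
$|F_i|>g$.

For step 3, note that a key $y$ belongs to at most $|N(y)|$ of the sets $F_i$,
and that a crowded key belongs to none. We reach the contradiction
\[
  mg~<~\sum_{i=1}^m|F_i|~\le~\beta^{2c+4}\,|Y|
  ~\le~\beta^{2c+4}\cdot\beta^{2c+2}g~=~mg. \qedhere
\]
\end{proof}

\subsection{Phase 3: Making the Keys Collide}

If no program is alive, put $\pi_3=\pi_2$. Otherwise, build a diverse list of
alive programs by appending programs for as long as possible. By
Claim~\ref{clm:list}, the process stops at a list $(P_1,\dots,P_k)$ with $k<m$.

If we appended any alive program $P$, it would have fewer than $|X|/(4\beta)$
fresh keys. By \eqref{eq:spread}, there are thus at least $|X|/(4\beta)$ keys
$x\in T_P$ such that $h_P(x)=h_{P_i}(x)$ for some $i\le k$ with
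$x\in T_{P_i}$. We now turn this agreement into a small set of cells that works
for all alive programs.

\begin{claim}\label{clm:sample}
There are a set $X'\subseteq X$ with $|X'|\ge|X|\cdot s/S$, and a set $C'$ of
at most $4096\beta ms$ cells, such that every alive $P$ has at least
$|X'|/\beta_3$ keys $x\in T_P\cap X'$ with $h_P(x)\in C'$.
\end{claim}

\begin{proof}
We first merge the list into one address function $a$. For each $x\in X$,
choose $i\in\{1,\dots,m\}$ uniformly and independently. Set
$a(x)=h_{P_i}(x)$ if $i\le k$ and $x\in T_{P_i}$, and let $a(x)$ be a fixed
cell otherwise. For an alive $P$, let
\[ A_P=\{x\in T_P : h_P(x)=a(x)\}. \]
Its expected size is at least $|X|/(4\beta m)$. Put $\gamma=8\beta m$. By
Fact~\ref{fact:chernoff}, we have $|A_P|\ge|X|/\gamma$ except with probability
$e^{-|X|/(32\beta m)}$. This is less than $2^{-s}$, because
$|X|\ge n\ge s_3$. Fix $a$ so that $|A_P|\ge|X|/\gamma$ for all alive $P$.

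Group the keys of $X$ by the value of $a$, and cut each group into as few
\emph{pieces} as possible of size at most $\lceil|X|/S\rceil\le2|X|/S$. There
are at most $2S$ pieces. Keep each piece independently with probability
$p=64\gamma s/S$; this is at most 1 because $S\ge s_3$. Let $X'$ be the union
of the kept pieces, and let $C'=a(X')$.

By Markov's inequality, each of the bounds
\[
  |C'|\le8pS=4096\beta ms
  \qquad\textnormal{and}\qquad
  |X'|\le4p|X|
\]
is violated with probability at most $\frac14$. For an alive $P$, the size of
$A_P\cap X'$ is a sum of independent variables in $[0,2|X|/S]$, with mean at
least $p|X|/\gamma=64s|X|/S$. By Fact~\ref{fact:chernoff},
\[
  |A_P\cap X'|~\ge~\frac{p|X|}{2\gamma}~=~\frac{32s|X|}S
\]
except with probability $e^{-4s}$. Since $2^se^{-4s}<\frac14$, some outcome
satisfies all these bounds.

For this outcome, $|X'|\ge32s|X|/S$, since at least one program is alive.
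Moreover, $|A_P\cap X'|\ge|X'|/(8\gamma)\ge|X'|/\beta_3$. Every
$x\in A_P\cap X'$ has $h_P(x)=a(x)\in C'$.
\end{proof}

Phase 3 uses the ground set $X'$, which has at least $S(S/s)^j$ keys. Its
family contains $P^{\pi_2,\Delta}$ for every alive $P$ and every patch $\Delta$
whose set of cells is $C'$. The domain is restricted to the keys
$x\in T_P\cap X'$ with $h_P(x)\in C'$. By Claim~\ref{clm:sample}, the domains
are large enough, and the family has at most
$2^{s+w|C'|}\le2^{s+4096\beta^2ms}\le2^{s_3}$ members. The induction hypothesis
gives $\pi_3$.

Now let $\Delta$ hold the contents of $C'$ in $M_{\pi_3}$. For each alive $P$,
the program $P^{\pi_2,\Delta}$ fails in $\pi_3$ on a key of Phase 3 whose first
cell is in $\Delta$. By Claim~\ref{clm:sim}, applied to $\pi_2,\pi_3,\pi_3$,
so does $P$.

Every program of $\calP$ therefore fails in $\pi_3$. A concentrated program
fails on a key of Phase 1, by Claim~\ref{clm:heavy}. A spread program that is
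not alive fails on a key of Phase 2, because $\pi_3$ extends $\pi_2$ by at most
$\ell_3$ insertions. An alive program fails on a key of Phase 3. This completes
the induction and proves Lemma~\ref{lem:elim}. \qed


\section{Conclusion}

Constant time for dynamic dictionaries in linear space requires randomness, and
the randomness must be hidden from the adversary. We leave three questions.

{\bf 1.} With polylogarithmic updates, the deterministic query time now lies
between $\lg\lg\lg n-O(1)$ and $(\lg\lg n)^{O(1)}$. What is the right answer?
Our third logarithm comes from the squaring in $c_j=16c_{j-1}^2$, which occurs
because Phase 3 divides its keys among all the functions on the list.

{\bf 2.} How fast can deterministic queries be when updates take constant time?
Our argument lets updates read the memory for free, and charging for reads may
give a much higher bound.

{\bf 3.} Our adversary performs exhaustive searches. What can be achieved
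against an adversary that sees the memory but runs in polynomial time?


\end{document}
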